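# Exponential mixing of accessible partially hyperbolic diffeomorphisms with nearly isometric center

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $f$ be a smooth, volume preserving, dynamically coherent partially hyperbolic diffeomorphism whose derivative on the center bundle is close enough to an isometry. We show that if $f$ is accessible, then it is exponentially mixing. The three bundles may have any dimensions, and no pinching or genericity is assumed. As an application, accessibility implies exponential mixing in a $C^1$-neighborhood, among smooth volume preserving maps, of each of the classical examples: time-one maps of Anosov flows and of frame flows, compact group extensions, and partially hyperbolic affine maps.

## 1. Introduction

A diffeomorphism $f$ of a closed connected manifold $M$ is *partially hyperbolic* if it has a dominated splitting $TM=E^s\oplus E^c\oplus E^u$ with $E^s$ contracted and $E^u$ expanded. It is *accessible* if any two points are joined by an *su-path*, that is, a finite chain of arcs in leaves of the stable and unstable foliations $W^s,W^u$. It is *dynamically coherent* if $E^c\oplus E^s$ and $E^c\oplus E^u$ are tangent to invariant foliations $W^{cs},W^{cu}$.

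Following the work of Grayson, Pugh and Shub [GPS], Pugh and Shub [PS] proved that an accessible volume preserving $f$ is ergodic, provided that it is dynamically coherent and $Df|_{E^c}$ is close to an isometry. Burns and Wilkinson [BW2] weakened these hypotheses and obtained the Kolmogorov property. These arguments give no rate of mixing (see [W1]).

**Question 1.** Does accessibility imply exponential mixing?

DeWitt and Dolgopyat [DD] conjecture that exponential mixing is open and dense among volume preserving partially hyperbolic systems. A first test of this is the following.

**Question 2.** Are the classical stably ergodic diffeomorphisms stably exponentially mixing?

Unless the center is hyperbolic on average, as in [D2], most known results use a group acting along the center. For Anosov flows see [D1, L, T, TZ1], and for compact group extensions see [D3]. Recently Wu [Wu] proved exponential mixing of ergodic frame flows in variable negative curvature, and Dong and Qiao [DQ] treated time changes of partially hyperbolic homogeneous flows. A perturbation of the time-one map destroys this group action. Tsujii and Zhang [TZ2] overcame this difficulty near the time-one map of a generic volume preserving Anosov flow in dimension three. Their paper is the starting point of the present one.

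We answer Question 1 in the setting of the theorem of Pugh and Shub. This answers Question 2 for the stably accessible examples.

### 1.1. Main result

Let $m$ be a smooth probability volume on $M$.

**Theorem 1.1.** *For every $d\ge3$ and $\Lambda\ge1$ there is $\epsilon>0$ with the following property. Let $f$ be a $C^\infty$, $m$-preserving, dynamically coherent partially hyperbolic diffeomorphism of a $d$-manifold. Assume that for some $\beta\in(0,1)$,*
$$\|Df|_{E^s}\|,\ \|Df^{-1}|_{E^u}\|\le\beta,\qquad \|Df^{\pm1}\|\le\beta^{-\Lambda},\qquad \|Df^{\pm1}|_{E^c}\|\le\beta^{-\epsilon}.\tag{1.1}$$
*If $f$ is accessible, then for every $\alpha\in(0,1]$ there are $C,c>0$ such that*
$$\Big|\int\phi\cdot\psi\circ f^n\,dm-\int\phi\,dm\int\psi\,dm\Big|\le Ce^{-cn}\|\phi\|_{C^\alpha}\|\psi\|_{C^\alpha},\qquad n\ge0.$$

In particular $(f,m)$ is Bernoulli, by [DKRH]. The center may have positive, negative and zero Lyapunov exponents at once, and its foliation need not be absolutely continuous.

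The theorem does not settle Question 1 under the weaker bunching condition of [BW2]. Unlike [TZ2], it does not cover dissipative perturbations, and we do not claim that $c$ is locally uniform in $f$.

### 1.2. Stable exponential mixing

**Corollary 1.2.** *Let $g$ be a $C^\infty$ volume preserving partially hyperbolic diffeomorphism with a smooth center foliation, such that $\|Dg^{\pm n}|_{E^c}\|$ grows subexponentially. Then every accessible, volume preserving $C^\infty$ diffeomorphism that is $C^1$-close to $g$ is exponentially mixing.*

*Proof.* A high iterate of $g$ satisfies (1.1) with strict inequalities, and this is a $C^1$-open condition. Dynamical coherence holds near $g$ because its center foliation is smooth [HPS]. Apply Theorem 1.1 to the iterate. ∎

This applies to time-one maps of volume preserving Anosov flows in any dimension, to compact group extensions of volume preserving Anosov systems, and to partially hyperbolic affine maps of compact homogeneous spaces. By [DW], exponential mixing holds on a $C^1$-open and dense subset of the neighborhood.

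If $g$ is stably accessible, it holds on a whole neighborhood. This is the case for accessible $g$ with center of dimension one or two [Di, AV], for accessible affine maps [PS], and for the stably accessible skew products and frame flows of [BW1, BP].

### 1.3. General approach and difficulties

We show that averaging along unstable leaves and then along stable leaves kills high frequencies at a polynomial rate. As in [D1], the cancellation comes from the failure of small su-quadrilaterals to close. There are three difficulties.

1. A quadrilateral acts on a center leaf by a nonlinear map, and these maps do not commute. There is no invariant Fourier decomposition along the center.
2. A large displacement gives no cancellation if it is a multiple of the wavelength. To exclude this we need control at almost every scale, and without pinching there are no uniform normal forms to provide it.
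3. Accessibility is global and qualitative. Moreover, the strong foliations are not known to be minimal.

### 1.4. Outline of the proof

Up to a tiny error, a quadrilateral is the time-one map of a vector field $\sum a_i(x)b_j(y)Z_{ij}$, where $x,y$ are its unstable and stable sides. The rough functions $a_i,b_j$ generalize the template functions of [T, TZ1, TZ2].

We show that they are tame at most scales. The argument is in the spirit of Yomdin and Burguet [Y, Bu]. The use of finite rank, and of jets whose order is bounded by that rank, also appears in [Wu].

Tameness gives cancellation for scalar phases. Here we combine the multiscale method of [D1, DJ] with the counting of large Fourier coefficients, as in [Kh].

We then lift the $Z_{ij}$ to a free nilpotent group, following Rothschild and Stein [RS]. Scalar cancellation propagates through that group by the flattening and high multiplicity scheme of [BG].

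Finally, if the brackets of the $Z_{ij}$ did not span the center, Journé's interpolation [J] would produce an almost su-saturated smooth submanifold. We exclude it by following its conormal bundle along an orbit. For group extensions a related argument is used in [Wu, §2].

### 1.5. Plan of the paper

Section 2 collects basic facts and Section 3 studies the templates. Section 4 states the main estimate, Theorem 4.1, and deduces Theorem 1.1. Section 5 reduces Theorem 4.1 to three propositions, which are proved in Sections 6–8.

### Notation

A number is *structural* if it depends only on $d$ and $\Lambda$. The basic small parameter is a length $r$. Multiplicative constants may depend on $f$ and on all exponents, but never on $r$. In expressions such as $r^{-C}$ or $\beta^{-Cn}$, the exponent $C$ is structural. The letter $\theta$ denotes a small structural Hölder exponent, which is decreased finitely many times. We put $d_c=\dim E^c$ and assume $d_c\ge1$, the Anosov case being classical.

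## 2. Basic properties and standing assumptions

We assume the hypotheses of Theorem 1.1. We rescale the metric so that local product structure holds at scale $10$. Large structural exponents will be chosen in the order
$$C_*,\quad L,\quad K,\quad L_1,\quad L_2=L_1+K+2,\quad L_3,$$
and $\epsilon$ is chosen last. The exponent $\theta$ is independent of all of them. We use three integer times, of order $\log(1/r)$, defined by
$$\beta^{n_0}\asymp r^4,\qquad \beta^{\theta N_1/2}\asymp r^{L_2},\qquad \beta^N\asymp r^{L_3}.$$
In particular we may assume $\beta^{-\epsilon N}\le r^{-1/2}$.

The following facts are standard; see [HPS, PSW, W2, BW2].

* **(P1)** The foliations $W^s,W^u$ have uniformly $C^\infty$ leaves. They are $\theta$-Hölder, and absolutely continuous with $\theta$-Hölder Jacobians.
* **(P2)** Given $k$, if $\epsilon$ is small then the leaves of $W^{cs},W^{cu}$ and $W^c=W^{cs}\cap W^{cu}$ are uniformly $C^k$. Also $W^s$ and $W^u$ are uniformly $C^k$ foliations inside the leaves of $W^{cs}$ and $W^{cu}$. The $k$-jets of these objects are $\theta$-Hölder functions of the point. The exponent does not depend on $k$, since the graph transform contracts jets of each order $\le k$ by at least $\beta^{1/2}$.
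* **(P3)** Any two points are joined by an su-path with a bounded number of legs of bounded length. The system $(f,m)$ is mixing.

Every statement about $W^u$ below has a counterpart for $W^s$, obtained by reversing time.

### 2.1. Boxes

**Lemma 2.1.** *Let $H$ be the center-stable holonomy between two bounded unstable plaques at distance at most $t$. Assume that $t_n=t\beta^{-\epsilon n}$ is small. Then there is an embedding $\iota$ of the first plaque into the leaf of the second with*
$$d(\iota x,Hx)\le C\beta^n,\qquad \max_{0\le j\le n}d(f^jx,f^j\iota x)\le Ct_n,\qquad|\log\operatorname{Jac}\iota|\le C(n+1)t_n^\theta.$$

*Proof.* The orbits of $x$ and $Hx$ stay $Ct_n$-close up to time $n$. Let $\pi$ project the $n$-th image of the first plaque to that of the second along a smooth field of transverse disks. Put $\iota=f^{-n}\pi f^n$. The Jacobian of $\pi$ is $1+O(t_n^\theta)$. The rest follows from backward contraction and the Hölder continuity of $E^u$. ∎

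The same shadowing shows that center-stable holonomies over a distance $O(r)$ are $\theta$-Hölder up to an additive error $O(r^{\theta/\epsilon})$.

A *box* is given by a point $p_0$ and two points $p,p'\in B(p_0,2r)$. We use smooth coordinates $(w^u,w^s,w^c)$ centered at $p_0$, with axes tangent to the splitting there. Let
$$X\subset W^u(p),\qquad Y\subset W^s(p'),\qquad\Gamma\subset W^c(p),\qquad\Gamma'\subset W^c(p')$$
be disks whose radii are large multiples of $r$. We identify them with their projections to the axes. Let $\mu,\nu$ be the normalized volumes of $X,Y$.

Let $S(x,z)$ be the stable plaque through $W^c(x)\cap W^u(z)$. Let $U(y,z')$ be the unstable plaque through $W^c(y)\cap W^s(z')$. Define a local diffeomorphism $g_{xy}:\Gamma\to\Gamma'$ by
$$S(x,z)\cap U(y,g_{xy}z)\ne\emptyset,$$
and call the point of intersection $[x,y,z]$. Its coordinates are $(x,y,z)+O(r^{1+\theta})$. We also have $Dg_{xy}=\mathrm{Id}+O(r^\theta)$.

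**Lemma 2.2.** *There is a measurable injection $q:X\times Y\times\Gamma\to M$, covering $B(p_0,r)$, with the following properties.*

1. *The map $q(x,\cdot,z)$ embeds $Y$ in a stable leaf.*
2. *We have $d(q(x,y,z),[x,y,z])\le r^{\theta/\epsilon}$.*
3. *We have $q^*m=c_0r^d(1+O(r^\theta))\,d\mu\,d\nu\,r^{-d_c}dz$, with a constant $c_0\asymp1$.*

*The forward orbit of $q(x,y,z)$ stays $r^{1/3}$-close to that of $x$ up to time $N$. The same holds for its backward orbit and that of $y$.*

*Proof.* Use Lemma 2.1 with $\beta^{-\epsilon n}\asymp r^{-1/2}$ to parametrize $W^u(z)$ by $X$. Use it again to parametrize by $Y$ the stable plaque through each resulting point. By (P1) and (P2), $m$ has a Hölder density with respect to the iterated volume along $\Gamma$, $W^u$ and $W^s$. ∎

### 2.2. Rare sets

An invariant probability is a *u-Gibbs state* if its conditional measures on unstable leaves are absolutely continuous. Their densities are then uniformly bounded above and below on plaques. We define *s-Gibbs states* in the same way.

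**Lemma 2.3.** *The only measure that is both u-Gibbs and s-Gibbs is $m$.*

*Proof.* Let $\lambda$ be such a measure and put $\tau=\beta^{\theta n/2}$. Let $T(q,t)$ be the set of $q'\in B(q,t\tau)$ such that $W^{cs}_{loc}(q')$ meets $f^{-n}W^u_t(f^nq)$ and $W^{cu}_{loc}(q')$ meets $f^nW^s_t(f^{-n}q)$. Put $J^u=|\det Df^n|_{E^u}|$ and $J^s=|\det Df^{-n}|_{E^s}|$.

Since $\tau\beta^{-\epsilon n}$ is exponentially small, $J^u$ and $J^s$ have bounded distortion on $T(q,t)$, and $m(T(q,t))\asymp\tau^{d_c}/J^uJ^s$. Also $q'\in T(q,t)$ implies $q\in T(q',t')$, where $t'$ depends only on $t$. Set
$$\Delta(q,t)=\tau^{-d_c}J^u(q)J^s(q)\,\lambda(T(q,t)).$$

Let $q'\in W^u_1(q)$. An unstable plaque meets $T(q,t)$ in volume $O(1/J^u(q))$. If it does meet this set, then it meets $T(q',t')$ in volume at least $c/J^u(q')$. Indeed, unstable holonomy is Lipschitz along the center, and it sends the stable side to a set of diameter $O(\beta^{\theta n})\ll\tau$. Since $J^s(q)\asymp J^s(q')$, we get $\Delta(q,t)\le C\Delta(q',t')$.

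The same holds along stable leaves, and so by (P3) for all $q,q'$. Fubini's theorem gives $\int\Delta(q',t')\,dm(q')\le C$. Hence $\Delta$ is bounded, uniformly in $n$. For continuous $h\ge0$, Fubini's theorem also gives $\int h\,d\lambda\le C\int h\,\Delta(\cdot,t')\,dm+o(1)$. So $\lambda\le Cm$, and $\lambda=m$ by ergodicity. ∎

A set $B\subset M$, depending on $r$, is *u-rare* if for some $c>0$ the set $f^{-N}B$ has volume $O(r^c)$ in every unit unstable plaque. We define *s-rare* sets using $f^NB$ and stable plaques.

**Lemma 2.4.** *Let $\varphi$ be continuous with $\int\varphi\,dm<0$. Then $\varphi=\varphi^u+\varphi^s$, with continuous summands, such that for some $c>0$ the following holds. For intervals $T\subset[-N,N]$ of length at least $n_0$, the set $\{\sum_{j\in T}\varphi^u\circ f^j\ge-c|T|\}$ is u-rare, uniformly in $T$. The corresponding set for $\varphi^s$ is s-rare.*

*Proof.* The u-Gibbs states $\lambda$ and the s-Gibbs states $\lambda'$ form compact convex sets. By the minimax theorem and Lemma 2.3,
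$$\inf_{h\in C^0}\ \max_{\lambda,\lambda'}\big(\lambda(\varphi+h)-\lambda'(h)\big)=m(\varphi)<0.$$
Choose $h$ for which the maximum is negative. After adding a constant to $h$, the function $\varphi^u=\varphi+h$ has negative mean for every $\lambda$, and $\varphi^s=-h$ has negative mean for every $\lambda'$.

Now use the large deviation theorem of [D4, CYZ]: if a continuous function has negative mean for all u-Gibbs states, then its $n$-th Birkhoff sum is nonnegative on an exponentially small part of any unit unstable plaque. Apply it to $\varphi^u+c$, and its time reversal to $\varphi^s+c$. ∎

## 3. Template functions and tame cubes

### 3.1. Templates

Let $J_q$ and $\hat J_q$ be the spaces of $K$-jets at $q$ of functions on $W^c(q)$ and on $M$. Unstable holonomies trivialize $J$ along unstable leaves, and $f$ acts by constant matrices in these trivializations. Thus $J\oplus\hat J$ and the action of $f$ on it are $C^\infty$ along unstable leaves, continuously in the leaf. We fix a metric and a connection $\nabla$ with the same regularity.

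Let $\pi^s:W^{cs}_{loc}(q)\to W^c(q)$ be the projection along stable leaves. The subbundle
$$\mathcal S_q=\{(h,\hat h)\in J_q\oplus\hat J_q:\ \hat h|_{W^{cs}(q)}=h\circ\pi^s\}$$
is invariant and continuous. It is $\theta$-Hölder along unstable leaves.

In a box, $W^{cs}(x)$ is a graph over $(w^s,w^c)$. On it, the label $z$ of the plaque $S(x,z)$ is a function of $(w^s,w^c)$. Split $\hat J_x$ into the ideal generated by $w^u-w^u(x)$ and the jets of functions of $(w^s,w^c)$. Then $\mathcal S_x$ is the graph of a linear map from the sum of $J_x$ and this ideal to the remaining summand. The entries of this map include the $K$-jets of the two functions just described.

Let $\mathbf a(x)$ be the vector formed by $x$ and these entries. Define $\mathbf b(y)$ symmetrically. In the equations defining $g_{xy}$, replace all functions by their Taylor polynomials. The implicit function theorem gives
$$g_{xy}(z)=\mathbf g(\mathbf a(x),\mathbf b(y),z)+O(r^K),\qquad|z|\le Cr,\tag{3.1}$$
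where $\mathbf g$ is $C^\infty$ on a neighborhood of fixed size, uniformly in the box.

Let $\mathcal A$ be the space of real polynomials in $\mathbf a$ of degree at most $D_0=\lceil K/\theta\rceil$. We write $|a|$ for the norm of the coefficients and put $D=\dim\mathcal A$. Viewed as functions on $X$, the elements of $\mathcal A$ are the *templates*. Define $\mathcal B$ on $Y$ in the same way.

The $D_0$-th tensor power of the Plücker line of $\mathcal S$ is an invariant line in a bundle $\mathcal E$ that is smooth along $W^u$. Let $\sigma$ be a unit vector spanning it. Every $a\in\mathcal A$ can be written as
$$a=\langle F^a,\sigma\rangle/\langle F^1,\sigma\rangle,\qquad|\langle F^1,\sigma\rangle|\asymp1,\tag{3.2}$$
where $F^a$ is a section of $\mathcal E^*$ that is polynomial in $x$ and linear in $a$.

A subscript $n$ on a section denotes its push-forward by $f^n$. On exterior powers of $\mathcal E^*$, the maps $f^{\pm n}$ act with norm $O(\beta^{-\Lambda_1n})$, where $\Lambda_1$ is structural.

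### 3.2. The radius of regularity

Let $\mathcal G$ be a space of dimension at most $e$ of $C^k$ sections of such an exterior power, over part of an unstable leaf. We will take $e=1$ or $e=D$, and $k>2(\Lambda e+2\Lambda_1)$.

The *radius* of $\mathcal G$ at $x$ is the supremum of the $\rho\le1$ such that, at every point of $B(x,\rho)$ and for every $G\in\mathcal G$,
$$\rho^j|\nabla^jG|\le\max_{i<e}\rho^i|\nabla^iG|,\qquad e\le j\le k.$$
By Gronwall's inequality, the right side varies by a bounded factor on this ball. The radius is $1$-Lipschitz in $x$. It changes by a bounded factor under a change of chart or one iterate of $f$.

Write $\rho_n(x)$ for the radius of $\mathcal G_n$ at $f^nx$, and put $\gamma=1/(2ke)$.

**Lemma 3.1.** *Let $\mathcal G$ be defined on an unstable ball $B(p,3t)$, with $t$ small. Let $E$ be the mean of $\min(\rho_0,t)^{-\gamma}$ on $B(p,2t)$.*

1. *If $\mathcal G$ consists of polynomials of degree less than $k$, then $E\le Ct^{-\gamma}$.*
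2. *The mean of $\rho_n^{-\gamma}$ on $B(p,t)$ is at most $C+C\beta^{\gamma n/4}E$.*
3. *Suppose $t\asymp r$ and $E\le Cr^{-\gamma}$. For every $\eta>0$ there are $\rho_*,c>0$ with the following property. Outside a subset of $B(p,t)$ of relative volume $O(r^c)$, we have $\rho_n\ge\rho_*$ for all but $\eta N_1$ of the times $n\in[n_0,N_1]$.*

*Proof.* (1) Rescale the ball to unit size and take an orthonormal basis of $\mathcal G$. Let $\mathcal W$ be the exterior product of the $(e-1)$-jets of this basis. By the generalized Wronskian criterion, $\mathcal W$ is a nonzero polynomial of degree less than $ke$. By compactness of the Grassmannian, $\sup|\mathcal W|\ge c$. Hence $\int|\mathcal W|^{-\gamma}\le C$.

For $G\in\mathcal G$ we have $\|G\|_{C^k}\le C|\mathcal W(x)|^{-1}|j^{e-1}G(x)|$. So the radius at $x$ is at least $c|\mathcal W(x)|$, and (1) follows.

(2) Take $\ell$ large and put $\tau=\beta^{\ell/2}$. Take $\bar s$ small depending on $\ell$. Define
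$$s_0=\min(\rho_0,t),\qquad s_{i+1}=\min(\rho_{(i+1)\ell},\ \tau^{-1}s_i,\ \bar s),\qquad V_i=s_i^{-\gamma}.$$
Each $s_i$ is $1$-Lipschitz for the distance at time $i\ell$. Let $B$ be the ball of radius $\tau^{-1}s_i(x)$ about $f^{(i+1)\ell}x$. Its preimage at time $i\ell$ has radius at most $\tau s_i(x)$. Hence $\log s_j$ varies by $O(\tau^{i-j+1})$ on $B$, for $j\le i$.

Rescale both $B$ and $B(f^{i\ell}x,s_i(x))$ to unit size. Up to $C^k$-errors that tend to zero with $\bar s$, the map $f^{-\ell}$ is then linear, with singular values in $[\beta^{\Lambda\ell},\tau]$, and its action on the bundle is constant. Suppose that $G_{i\ell}$ has rescaled $(e-1)$-jet of size one. Then everywhere on $3B$,
$$|D^kG_{(i+1)\ell}|\le C\tau^k\beta^{-\Lambda_1\ell},\qquad|j^{e-1}G_{(i+1)\ell}|\ge c\beta^{(\Lambda e+\Lambda_1)\ell},$$
with $C,c$ independent of $\ell$. By the choice of $k$, the first bound is much smaller than the second. So the argument for (1) applies through the Taylor polynomials of degree $k-1$.

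It shows that the mean of $V_{i+1}$ on $B$ is at most $C\tau^\gamma V_i(x)+C_\ell$. Cover by such balls with bounded multiplicity and use bounded distortion. For large $\ell$ we obtain
$$\int_{X_{i+1}}V_{i+1}\Phi\le\int_{X_i}(\beta^{\gamma\ell/4}V_i+C)\Phi,\qquad\beta^{\gamma\ell/4}\le\tfrac14,\tag{3.3}$$
for every weight $\Phi>0$ that varies by at most a factor $2$ on these balls. Here the balls $X_i$ decrease from $B(p,2t)$ and contain $B(p,t)$. This is possible because the preimage of $B$ at time zero has radius at most $\tau^{i+1}t$. Taking $\Phi=1$ proves (2).

(3) For large $A$, let $\phi(V)=(1+V/A)/(1+V/4A)$ and $\Phi_i=\prod_{n_0/\ell\le j<i}\phi(V_j)$. The integrals $\int_{X_i}(1+V_i/A)\Phi_i$, taken for normalized volume, start with a bounded value by (2). By (3.3) they grow by a factor of at most $1+C/A$ at each step. Since $\phi\ge1$, and $\phi(V)\ge8/5$ for $V\ge A$, Markov's inequality gives (3) when $A$ is large in terms of $\eta$. ∎

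### 3.3. Smooth relations between templates

Let $e_k(q)$ be the largest rank of a $C^k$ subbundle of $\mathcal E^*$ that annihilates $\sigma$ over a neighborhood of $q$ in $W^u(q)$. This Borel function is invariant, so it is almost everywhere a constant $e_k$. The constants are nonincreasing in $k$. We can therefore fix $k$, as large as the estimates below require and with a structural upper bound, such that $e_{k-1}=e_k$. This choice is made before that of $L_3$.

On almost every leaf, the open set $\{e_k(\cdot)>e_k\}$ is empty. So annihilating subbundles of rank $e_k$ agree wherever they overlap. By backward recurrence, they cover almost every leaf entirely. They form an invariant subbundle $\mathcal N$, which is $C^k$ along almost every unstable leaf.

Let $\Pi$ be a unit section of the top exterior power of $\mathcal N$. Let $\hat\rho$ be the radius of $\mathbb R\Pi$, with $e=1$. Normalizing a section decreases its radius by at most a bounded factor. So Lemma 3.1(2) bounds the upper limit of the means of $\hat\rho^{-\gamma}\circ f^n$ on almost every plaque, by a uniform constant. By invariance of $m$, truncation and Fatou's lemma,
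$$\int\hat\rho^{-\gamma}\,dm<\infty.\tag{3.4}$$

A point of such a leaf is a *u-reference point* if $\hat\rho\ge r^{1/2}$ there.

**Lemma 3.2.** *If $L_3$ is large, the set of points at distance more than $r$ from all u-reference points is u-rare.*

*Proof.* Cover a unit unstable plaque by disks of radius $r^2$. By (3.4) and Fubini's theorem, each disk lies within $r^2$ of a typical unstable disk of radius $Cr^2$ on which $\hat\rho^{-\gamma}$ has mean $O(r^{-2d})$. By Lemma 3.1(2), $\hat\rho^{-\gamma}\circ f^N$ has bounded mean there. So all but a proportion $O(r^{\gamma/2})$ of that disk is sent by $f^N$ to reference points. Apply Lemma 2.1 with $t=Cr^2$ and $n=N$. ∎

From now on, in each box $p$ is a u-reference point and $p'$ is an s-reference point.

### 3.4. Tame cubes

Leaf volume is doubling for the dynamical balls $f^{-n}W^u_1(f^nx)$. By Christ's theorem [Ch], there are nested partitions of $W^u(p)$, modulo null sets, into *cubes* of depth $n=0,1,\dots$ with the following property. If $I$ has depth $n$, then $f^nI$ has diameter at most $1$ and contains a ball of fixed radius.

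Let $I_n(x)$ be the cube of depth $n$ containing $x$. Let $I^+$ be the preimage under $f^n$ of the $1$-neighborhood of $f^nI$. Put
$$\|a\|_I=\operatorname{osc}_Ia+\beta^{\theta n}r^{L_2}|a|,\qquad a\in\mathcal A.$$

**Proposition 3.3.** *There are a structural $\Lambda_2$ and families of "$\kappa$-tame" cubes, increasing with $\kappa$, with the following properties. Let $I$ be $\kappa$-tame of depth $n$, and let $I'\subset I$ have depth $n+j\le N_1$.*

1. *We have $\|a\|_{I'}\le C_\kappa\beta^{\theta j}\|a\|_I$ and $\operatorname{osc}_{I^+}a\le C_\kappa\|a\|_I$.*
2. *If $I'$ is also $\kappa$-tame, then $\|a\|_I\le C_\kappa\beta^{-\Lambda_2j}\|a\|_{I'}$.*

*Moreover, for every $\eta>0$ there are $\kappa$, $c>0$, a continuous $\varphi$ on $M$ with $\int\varphi\,dm<0$, and in each box a set $X_\eta$ with $\mu(X_\eta)=O(r^c)$, such that:*

3. *If $x\notin X_\eta$ and $\sum_{n=n_0}^{N_1}\varphi(f^nx)<0$, then $I_n(x)$ is $\kappa$-tame for all but $\eta N_1$ of the $n\in[n_0,N_1]$.*

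*Proof.* Let $\tilde\Pi$ be the Taylor polynomial of $\Pi$ at $p$ of degree $k-1$. On $X$ it differs from $\Pi$ by $O(r^{k/2})$. The polynomial sections $G^a=\tilde\Pi\wedge F^a$ form a space $\mathcal G$ of dimension at most $D$. Since $\mathcal N$ annihilates $\sigma$, (3.2) gives
$$\sigma\lrcorner(\Pi_n\wedge F^a_n)=\pm(a\circ f^{-n})\,\langle F^1_n,\sigma\rangle\,\Pi_n.\tag{3.5}$$
Put $\varpi_n=|\langle F^1_n,\sigma\rangle||\Pi_n|$ and $\mathsf e=\beta^{N_1}r^{L_2}|a|$. If $k$ is large enough, then for $n\le N_1$,
$$|G^a_n-\Pi_n\wedge F^a_n|\le\mathsf e\,\varpi_n.$$

Let $M_n(x,a)=(|j^{D-1}G^a_n|/\varpi_n)(f^nx)$. These quantities evolve pointwise under invertible linear cocycles. So for a structural $\Lambda_2\ge1$,
$$M_n(x,a)\le C\beta^{-\Lambda_2j}M_{n+j}(x,a).\tag{3.6}$$

Call $I$ *$\kappa$-tame* if the following hold for all $a\in\mathcal A$, $x\in I$ and $x',x''\in I^+$:
$$M_n(x,a)\le\kappa\big(\sup\nolimits_I|a|+\mathsf e\big),\qquad|a(x')-a(x'')|\le\kappa\big(M_n(x,a)\,d(f^nx',f^nx'')^\theta+\mathsf e\big).$$
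Here $\sup_I|a|$ refers to the values of the function $a$. Applying these inequalities and (3.6) to $a-a(x)$, with $x\in I'$, proves (1) and (2).

For (3), apply Lemma 3.1(3) to $\mathbb R\Pi$ and to $\mathcal G$. For $\mathcal G$ we use an order of differentiability larger than $k$ and than its degree. We obtain $\rho_*$ and $X_\eta$ such that, outside $X_\eta$, both radii are at least $\rho_*$ at all but $\eta N_1/3$ of the times.

Consider such a time $n$, and let $B=B(f^nx,\rho_*)$. On $B$, the $C^k$ norm of $G^a_n$ is comparable to its $(D-1)$-jet at any point. By interpolation, it is also comparable to its supremum on any ball of a fixed smaller radius $\rho'$. By bounded distortion, $\log\varpi_n$ has bounded Hölder seminorm on $B$.

Fix $\ell_*$ so that $I=I_{n+\ell_*}(x)$ satisfies $f^nI^+\subset B$. Fix $\rho'$ so that $f^nI$ contains a ball of radius $\rho'$. The second inequality defining tameness now follows from (3.5).

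For the first, let $\mathcal Z$ be the set of $q\in M$ with the following property. On some unstable ball of radius $\rho'$ within $B(q,\rho_*)$ there is a section $G$ of decomposable $(e_k+1)$-covectors such that $\sup|G|=1$, $\|G\|_{C^{k-1,1}}\le C$ and $\sigma\lrcorner G=0$. The constant $C$ is the one just obtained.

The set $\mathcal Z$ is closed by Ascoli's theorem. Where $G\ne0$, it defines a $C^{k-1}$ annihilating subbundle of rank $e_{k-1}+1$. Hence $m(\mathcal Z)=0$. Choose a continuous $h\ge0$, equal to $1$ on a neighborhood of $\mathcal Z$, with $\int h\,dm<\eta/3$. Put $\varphi=h-\eta/3$.

Suppose $f^nx$ is outside this neighborhood. By compactness, every section $G$ as above, but not required to be decomposable or to annihilate $\sigma$, satisfies
$$\sup\big(|\sigma\lrcorner G|+\operatorname{dist}(G,\text{decomposable covectors})\big)\ge c.$$
Apply this to a multiple of $G^a_n$ and use (3.5). We get $M_n(x,a)\le C(\sup_I|a|+\mathsf e)$. So $I$ is $\kappa$-tame for a fixed $\kappa$, and (3) follows. ∎

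## 4. The smoothing estimate

Let $\mathcal Lh=h\circ f^{-1}$ be the transfer operator. Let $A_uh(q)$ be the mean of $h$ on $W^u_1(q)$, weighted by a fixed smooth bump function of the distance to $q$. Define $A_s$ similarly. By (P1), these operators and their adjoints have Hölder kernels along the leaves and are bounded on $L^2$.

Comparing nearby plaques by Lemma 2.1 gives
$$\|A_u^*\mathcal L^{-n}h\|_{C^{\theta\alpha}}\le C(n+1)\beta^{-\epsilon n}\|h\|_{C^\alpha},\qquad n\ge0,\quad0<\alpha\le1.\tag{4.1}$$

Let $P_j$, $j\ge0$, be the spectral projection of the Laplacian to frequencies $\asymp2^j$, with $\sum_jP_j=\mathrm{Id}$. For each $j$ define $r$ by $2^j=r^{-L}$, and write $N=N(j)$.

**Theorem 4.1.** *There are $C,\delta>0$ such that $\|A_s^*\mathcal L^{2N(j)}A_uP_j\|_{L^2\to L^2}\le C2^{-\delta j}$.*

*Proof of Theorem 1.1.* Call this operator $K_j$. It maps $L^2$ to $H^\theta$ with norm $O(2^{Cj})$. By interpolation, for small $b>0$ it maps $H^{-b}$ to $H^b$ with norm $O(2^{-\delta j/2})$.

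Let $j_n$ be the largest $j$ with $4N(j)\le n$. Define a bilinear form $R_n$ by
$$\langle\mathcal L^{2n}\phi,\psi\rangle=\sum_{j\le j_n}\langle K_j\mathcal L^n\phi,\mathcal L^{2N(j)-n}\psi\rangle+R_n(\phi,\psi).\tag{4.2}$$
For $\phi,\psi$ of unit $C^1$ norm and $j\le j_n$, we have
$$\|(1-A_u)\mathcal L^n\phi\|_\infty\le C\beta^n,\qquad\|(1-A_s)\mathcal L^{2N(j)-n}\psi\|_\infty\le C\beta^{n/2}.$$
By (4.1),
$$\Big\|\sum_{j>j_n}P_jA_u^*\mathcal L^{-n}\psi\Big\|_2\le C(n+1)2^{-\theta j_n}\beta^{-\epsilon n}.$$
This is exponentially small, since $\epsilon$ is chosen after $L_3$. So $R_n$ is exponentially small on $C^1\times C^1$. It is $O(n)$ on $L^2\times L^2$. By interpolation it is $O(e^{-cn})$ on $H^b\times H^b$.

Let $\Theta(n)$ be the norm of $\mathcal L^n:H^b\to H^{-b}$ on functions of mean zero. Up to a constant, it also bounds $\mathcal L^{-n}$, by duality. The norm of $\mathcal L^{2N(j)}$ on $H^{-b}$ is $O(2^{Cbj})$. So for small $b$, (4.2) gives
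$$\Theta(2n),\ \Theta(2n+1)\le C\Theta(n)^2+Ce^{-cn}.$$
Mixing and the compactness of $H^b\subset L^2$ give $\Theta(n)\to0$.

For a suitable constant $C'$, the sequence $\Theta'(n)=C'(\Theta(n)+e^{-cn/2})$ therefore tends to zero and satisfies $\Theta'(2n),\Theta'(2n+1)\le\Theta'(n)^2$. Such a sequence decays exponentially. Take $b<\alpha$. ∎

## 5. Proof of Theorem 4.1

Suppose that the theorem fails. Then along a sequence $r\to0$ there are $\phi,\psi$ of unit $L^2$ norm such that
$$v=\mathcal L^NA_uP_j\phi,\qquad w=\mathcal L^{-N}A_s\psi\qquad\text{satisfy}\qquad|\langle v,w\rangle|\ge r^{o(1)}.\tag{5.1}$$
All objects below depend on $r$ in this sequence. We record three properties.

* **(V1)** The supremum of $v$ and its $\theta$-Hölder norm along center leaves are $O(r^{-dL-1})$. Its Hölder norm on $M$ is $O(r^{-C})$. If $L_3$ is large, then $\|\nabla^uv\|_\infty$ and $\|\nabla^sw\|_2$ are $O(r)$.
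* **(V2)** By (4.1), $|\int vh\,dm|\le Cr^{\theta\alpha L/2-1}\|h\|_{C^\alpha}$.
* **(V3)** If $B$ is u-rare, then $\|1_Bv\|_2=O(r^c)$ for some $c>0$. Indeed, the supremum of $|A_uh|^2$ on a unit plaque is bounded by a constant times the mean of $|h|^2$ on a larger plaque. The same holds for $w$ and s-rare sets.

### 5.1. Reduction to a pair of cubes

Take a partition of unity by $O(1/r)$-Lipschitz functions, supported on balls of radius $r$ with bounded overlap. By Lemma 3.2 and (V3), we may discard the balls that are not near both kinds of reference point. Each remaining ball gives a box.

In a box, let $\mathbf w(x,z)$ be the mean of $w$ over $q(x,Y,z)$. Let $\mathbf v(y,z')$ be the value of $v$ at $W^c(y)\cap W^s(z')$, cut off smoothly outside the range $|z'|\le Cr$ that is needed.

By (V1), we may mollify $\mathbf v$ in $z'$, with uniform error $O(r)$, so that it is $r^{-L_0}$-Lipschitz in $z'$. The exponent $L_0$ depends only on $L$, $d$ and $\theta$. We choose $K\ge L_0+2C_*+d+1$.

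By Lemma 2.2 and (V1), we have $v(q(x,y,z))=\mathbf v(y,g_{xy}z)+O(r)$. So, up to a total error $O(r^\theta)$, the number $\langle v,w\rangle$ is the sum over the boxes of $c_0r^d\,\mathcal I(\mathbf v)$, where
$$\mathcal I(\mathbf v)=\int\chi(x,y,z)\,\mathbf v(y,g_{xy}z)\,\mathbf w(x,z)\,d\mu\,d\nu\,r^{-d_c}dz.$$
Here $\chi$ is the bump function of the ball, written in coordinates. Norms in a box refer to the measure in this integral, and $\sum r^d(\|\mathbf v\|^2+\|\mathbf w\|^2)\le C$.

**The part that is smooth along the center.** Put $\varrho=r^{2C_*+1}$. Let $\bar{\mathbf v}$ be the convolution of $\mathbf v$, in $z'$, with a mollifier $\varphi_\varrho\ge0$ at scale $\varrho$.

Fix $(x,z)$ and regard $\chi(x,y,z)\varphi_\varrho(g_{xy}z-z')$ as a function of the plaque $U(y,z')$. Multiply it by a bump function of $w^u/r$. Up to an error $O(r^{\theta/\epsilon}\varrho^{-C})$, the resulting function on $M$ has Hölder norm $O(\varrho^{-C})$, with exponents independent of $L$.

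Apply (V2) to this function, with $L$ large, and compute the integral by Lemma 2.2. We get
$$\Big|\int\chi\,\bar{\mathbf v}(y,g_{xy}z)\,d\nu\Big|\le Cr+Cr^\theta\int(|\mathbf v|*\varphi_\varrho)(y,g_{xy}z)\,d\nu.$$
Hence the terms $\mathcal I(\bar{\mathbf v})$ contribute $O(r^\theta)$ in total. It remains to bound $\mathcal I(\mathbf v-\bar{\mathbf v})$.

**Good points.** For $i\ge1$, let $\varphi_i$ and $X_{1/i}$ be given by Proposition 3.3 with $\eta=1/i$. Let $O$ be the open set of Proposition 5.3 below. Let $\varphi_0$ be continuous, of negative mean, and positive outside $O$. Split each $\varphi_i$ as in Lemma 2.4.

Given $i_*$, call $x\in X$ *good* if the following conditions hold.

* For $1\le i\le i_*$, we have $x\notin X_{1/i}$, and the Birkhoff sums at $x$ of $\varphi_i^u$ and $\varphi_i^s$ over $[n_0,N_1]$ are negative.
* The Birkhoff sums at $x$ of $\varphi_0^u$ and $\varphi_0^s$ over $[t,2t]$ are negative for all $n_0\le t\le N/2$.

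Define good points $y\in Y$ by reversing time.

The pairs $(x,y)$ in which either point is not good lie in a union $\mathcal R^u\cup\mathcal R^s$. On $\mathcal R^u$, either $x$ belongs to one of the sets $X_{1/i}$, or $q(x,y,z)$ belongs to a fixed u-rare set for every $z$. This uses the shadowing in Lemma 2.2. The set $\mathcal R^s$ has the symmetric property.

By (V3), the sum over the boxes of $r^d\|1_{\mathcal R^u}\mathbf v\|^2$ is $O(r^c)$. The same holds for $\bar{\mathbf v}$, because $\mathcal R^u$ does not depend on $z$. It also holds for $1_{\mathcal R^s}\mathbf w$. So for fixed $i_*$, these pairs contribute $O(r^c)$.

We let $i_*\to\infty$ so slowly that their contribution is less than half of $|\langle v,w\rangle|$. Write $X',Y'$ for the resulting sets of good points.

**Roots.** For a fixed $\kappa_0$, every $x\in X'$ lies in a $\kappa_0$-tame cube with depth in $[n_0,2n_0]$. Call the maximal such cubes *roots*, and do the same in $Y$. Roots are disjoint. On a product of roots $I\times J$, the function $\chi$ depends only on $z$, up to $O(r)$, and can be absorbed in $\mathbf w$.

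Let $\mu_I$ be the normalized volume of $I$, restricted to $X'$, and define $\nu_J$ likewise. Both measures have mass at most one. By the Cauchy–Schwarz inequality, (5.1) is contradicted once we prove, for some $\delta>0$, that
$$\Big\|\int(\mathbf v-\bar{\mathbf v})(y,g_{xy}z)\,d\nu_J(y)\Big\|_{L^2(\mu_I\times r^{-d_c}dz)}\le r^\delta\big(\|\mathbf v\|_{L^2(\nu_J\times r^{-d_c}dz)}+1\big).\tag{5.2}$$
For each $r$ we fix the box and the pair of roots for which the ratio of the two sides is largest.

### 5.2. The nilpotent model

Fix good points $x_0\in I$ and $y_0\in J$. The holonomy around a quadrilateral is
$$\tilde g_{xy}=g_{x_0y}^{-1}\,g_{xy}\,g_{xy_0}^{-1}\,g_{x_0y_0}.$$
By (3.1) it is, up to $O(r^K)$, a smooth function of $(\mathbf a,\mathbf b,z)$. This function is the identity when $\mathbf a=\mathbf a(x_0)$ or $\mathbf b=\mathbf b(y_0)$.

On polynomial vector fields of degree at most $K$, the map $Z\mapsto j^K_0(\exp Z-\mathrm{id})$ is a local diffeomorphism at zero. Invert it, and expand the result to degree $D_0$ in $\mathbf a-\mathbf a(x_0)$ and $\mathbf b-\mathbf b(y_0)$. Both differences are $O(r^\theta)$. We get $\tilde g_{xy}=\exp Z(x,y)+O(r^K)$. The coefficients of $Z$ are bounded elements of $\mathcal A_0\otimes\mathcal B_0$, where $\mathcal A_0$ and $\mathcal B_0$ consist of the templates vanishing at $x_0$ and at $y_0$.

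On $\mathcal A_0$, replace the seminorm $\operatorname{osc}_I$ by a uniformly equivalent Euclidean one, and diagonalize it with respect to $|\cdot|$. Discard the directions in which $\operatorname{osc}_Ia\le r^K|a|$. Normalize the remaining basis vectors $a_i$ so that
$$\operatorname{osc}_I\sum t_ia_i\asymp|t|,\qquad|a_i|\le Cr^{-K}.\tag{5.3}$$
Choose $b_j$ in the same way. By Proposition 3.3(1), these functions are bounded on $I^+$ and $J^+$, and the discarded terms are $O(r^K)$ there. Thus, on $I^+\times J^+$ and for $|z|\le Cr$,
$$\tilde g_{xy}(z)=\exp\Big(\sum_{i,j}a_i(x)b_j(y)Z_{ij}\Big)(z)+O(r^K).\tag{5.4}$$
By (5.3), the polynomial vector fields $Z_{ij}$ have coefficients $O(r^\theta)$. Put $\mathbf c(x,y)=(a_i(x)b_j(y))_{ij}\in\mathbb R^{D'}$. After passing to a subsequence, $D'$ is constant.

Let $\mathbb G$ be the free nilpotent Lie group of step $D_0$ generated by $\mathbb R^{D'}$. We identify it with its Lie algebra $\mathfrak g$ by exponential coordinates. Define a linear map $\xi\mapsto Z_\xi$ by sending each bracket of generators of length at most $D_0$ to the same bracket of the $Z_{ij}$. We use the sign convention for left actions, and put $\Phi(e^\xi)=\exp Z_\xi$. On bounded sets, the Baker–Campbell–Hausdorff formula gives
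$$\Phi(g)\circ\Phi(h)=\Phi(gh)+O(r^K),\tag{5.5}$$
in $C^1$ with respect to all variables.

We now state the three ingredients of the proof. In the first, $L_1$ may be any structural exponent.

**Proposition 5.1** (Scalar cancellation). *For every $\eta>0$ there is $\delta>0$ such that, for small $r$ and $r^{-\eta}\le|\zeta|\le r^{-L_1}$, the operator $L^2(\nu_J)\to L^2(\mu_I)$ with kernel $e^{i\zeta\cdot\mathbf c(x,y)}$ has norm at most $r^\delta$.*

For a function $u$ on $J\times\mathbb G$, let $\|u\|_t$ be its norm in $L^2(\nu_J;H^t(\mathfrak g))$. Put
$$Tu(x,g)=\int u(y,e^{\mathbf c(x,y)}g)\,d\nu_J(y).$$

**Proposition 5.2** (Nilpotent cancellation). *Let $L_1$ be large in terms of $K$. For every $\eta>0$ there is $\delta>0$ such that, for $u$ supported over a fixed compact subset of $\mathbb G$,*
$$\|Tu\|_0\le C\big(r^\delta\|u\|_0+r^{-\eta}\|u\|_{-1}+r^K\|u\|_1\big).$$

**Proposition 5.3** (Spanning). *There are a structural $C_*$ and a nonempty open set $O\subset M$, both independent of $K\ge2C_*$, with the following property. Suppose that the forward orbit of $x_0$ and the backward orbit of $y_0$ enter $O$ during every time interval $[t,2t]$ with $n_0\le t\le N/2$. Then for small $r$ and $|z|\le Cr$, the map $\xi\mapsto Z_\xi(z)$ is onto $\mathbb R^{d_c}$, with singular values at least $r^{C_*}$.*

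### 5.3. Proof of (5.2)

We can write $\mathbf v-\bar{\mathbf v}$ as $\varrho$ times the divergence, in $z'$, of a vector field of norm $O(\|\mathbf v\|)$. So the function $\mathbf v'(y,z)=(\mathbf v-\bar{\mathbf v})(y,g_{x_0y}z)$ satisfies
$$\mathbf v'=\varrho\Big(\mathbf v_0+\sum_{i\ge1}\partial_{z_i}\mathbf v_i\Big),\qquad\|\mathbf v_i\|\le C\|\mathbf v\|\quad(i\ge0),$$
with all terms supported in $|z|\le Cr$. After a change of variable in $z$ that depends on $x$, the left side of (5.2) is comparable to the norm of
$$\mathbf T(x,z)=\int\mathbf v'(y,\tilde g_{xy}z)\,d\nu_J(y).$$

Let $\chi_0$ be a bump function equal to one on a large ball of $\mathbb G$. Put $u_z(y,g)=\chi_0(g)\mathbf v'(y,\Phi(g)z)$. By (5.4) and (5.5), for $g$ in the unit ball,
$$Tu_z(x,g)=\mathbf T(x,\Phi(g)z)+O(r^{K-L_0}).$$

By Proposition 5.3 and (5.5), the map $g\mapsto\Phi(g)z$ is a submersion wherever its value has size $O(r)$. There the fields $\partial_{z_i}$ lift to vector fields on $\mathbb G$ of $C^1$ norm $O(r^{-2C_*})$. The maps $\Phi(g)$ have Jacobians close to one. Integration by parts therefore gives
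$$\int\|u_z\|_{-1}^2\,r^{-d_c}dz\le C(\varrho r^{-2C_*})^2\|\mathbf v\|^2=Cr^2\|\mathbf v\|^2.$$
We also have $\int\|u_z\|_0^2\,r^{-d_c}dz\le C\|\mathbf v\|^2$ and $\|u_z\|_1\le Cr^{-L_0}$.

Apply Proposition 5.2 to $u_z$ with $\eta=1/2$, square, and integrate in $z$. This proves (5.2), and with it Theorem 4.1. ∎

## 6. Proof of Proposition 5.1

**Lemma 6.1.** *For every $\eta>0$ there is $\delta>0$ such that the following holds for small $r$. Let $\|u\|_{L^2(\mu_I)}\le1$. Let $\mathcal Q\subset\mathcal A$ be $1$-separated for $\|\cdot\|_I$. Suppose that every $a\in\mathcal Q$ satisfies $|a|\le r^{1-L_2}$ and $|\int ue^{ia}d\mu_I|\ge r^\delta$. Then $\#\mathcal Q\le r^{-\eta}$.*

*Proof.* Extend $u$ by zero outside $X'$. Fix a small $\eta'$. Choose $\kappa\ge\kappa_0$ so that each point of $X'$ lies in at most $\eta'N_1$ cubes, of depth in $[n_0,N_1]$, that are not $\kappa$-tame. For a cube $Q\subset I$, let $E_Q$ denote the mean over $Q$, and put
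$$\hat u_Q(a)=E_Q(ue^{ia}),\qquad h_Q(a)=\sup_{a'\in\mathcal A}\frac{|\hat u_Q(a')|}{1+\|a'-a\|_Q}.$$

Let $x\in Q$ and $b\in\mathcal A$, with $\|b\|_Q\le1$. The function $t\mapsto e^{-itb(x)}\hat u_Q(a+tb)$ has its spectrum in $[-\|b\|_Q,\|b\|_Q]$. It is bounded by $h_Q(a)(1+|t|\|b\|_Q)$. Bernstein's inequality gives
$$|\hat u_Q(a+b)-e^{ib(x)}\hat u_Q(a)|\le C\|b\|_Q\,h_Q(a),\tag{6.1}$$
with an absolute constant $C$.

Choose $\ell_0$ so that $c_1=C_\kappa\beta^{\theta\ell_0}$ is below a small absolute constant. Then choose $\ell\ge\ell_0/\eta'$. Group the depths from that of $I$ to $N_1$ into blocks of length $\ell$. If $Q$ is at the top of a block, let $Q'$ range over its descendants at the bottom of the block. The seminorms decrease with depth, so $h_Q\le E_Qh_{Q'}$. Define the *loss*
$$\lambda_Q(a)=\log\big(E_Qh_{Q'}(a)^2/h_Q(a)^2\big)\in[0,\infty],$$
with $\lambda_Q=\infty$ if $h_Q=0$.

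**Claim.** *Given $\tau>0$, there is $\lambda_0>0$ with the following property for small $r$. Let $a,a'\in\mathcal Q$ both have loss at most $\lambda_0$ at $Q$. Let $R\subset Q$ be tame and at least $\ell_0$ levels above the bottom of the block. Then $\|a-a'\|_R\le1$ implies $\|a-a'\|_R\le\tau$.*

To prove the claim, let $o(1)$ refer to $\lambda_0,r\to0$. Take $a^*$ nearly attaining the supremum $h_Q(a)$. Put $s=\|a^*-a\|_Q$ and $w_{Q'}=\hat u_{Q'}(a^*)/(1+s)$. Then
$$|w_{Q'}|\le\frac{1+\|a^*-a\|_{Q'}}{1+s}\,h_{Q'}(a)\le h_{Q'}(a),\qquad|E_Qw_{Q'}|^2\ge(1-o(1))E_Qh_{Q'}(a)^2.$$
Each $Q'$ has relative volume bounded below in terms of $\ell$. So all the $w_{Q'}$ are nearly equal, and the first two inequalities are nearly equalities.

For $Q'\subset R$ we have $\|a^*-a\|_{Q'}\le c_1s$. Hence $s=o(1)$. By (6.1), for every $Q'$,
$$\hat u_{Q'}(a)=(1+o(1))\hat u_Q(a),\qquad h_{Q'}(a)=(1+o(1))|\hat u_Q(a)|.$$
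The same holds for $a'$.

Put $b=a'-a$ and $t=\|b\|_R\le1$. Apply (6.1) on the cubes $Q'\subset R$. It shows that $e^{ib}$ is constant on $R$ up to $O(c_1t)+o(1)$. But $\operatorname{osc}_Rb=t-O(r)$. Therefore $t=o(1)$, and the claim is proved.

Let $\lambda(a,x)$ be the sum of the losses along the cubes containing $x$. Telescoping, and using $h_Q^2\le E_Q|u|^2$ at the last level, gives
$$r^{2\delta}\le h_I(a)^2\le\int|u|^2e^{-\lambda(a,x)}\,d\mu_I(x).$$
So the set $\{x:\lambda(a,x)\le3\delta\log(1/r)\}$ has $|u|^2\mu_I$-measure at least $r^{2\delta}/2$. Hence some $x\in X'$ belongs to these sets for at least $r^{2\delta}\#\mathcal Q/2$ elements $a$. At the cost of a factor $2^{N_1/\ell}$, we keep a subset $\mathcal Q'$ of them for which the same blocks have loss greater than $\lambda_0$.

Apply the claim with $\tau=\beta^{\Lambda_2}/(2C_\kappa)$. Call a depth $n$ *usable* if the claim applies to $R=I_n(x)$ for the elements of $\mathcal Q'$. If $\delta$ is small, at most $4\eta'N_1$ depths are not usable.

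At a usable depth, the relation $\|a-a'\|_{I_n(x)}\le1$ divides $\mathcal Q'$ into classes of diameter at most $\tau$. At the last usable depth there is only one class, since $\|a\|_{I_n(x)}\le C\beta^{\theta n}|a|=O(r)$ for $n\ge N_1/2$.

Now pass from a usable depth to the preceding one, or to the root, skipping $j$ depths. By Proposition 3.3(2), a class has diameter at most $\beta^{-\Lambda_2j}/2$ for the new norm. So it does not split if $j=0$. In general it splits into at most $(3\beta^{-\Lambda_2})^{Dj}$ classes, or contains at most that many $1$-separated points. Thus
$$\#\mathcal Q'\le(3\beta^{-\Lambda_2})^{4D\eta'N_1}.$$
The base of this power does not depend on $\kappa$. Choosing first $\eta'$ and then $\delta$ small proves the lemma. ∎

*Proof of Proposition 5.1.* Apply Lemma 6.1 on $J$ with $\eta/2$, obtaining $\delta_1$. Apply it on $I$ with $\delta_1/2$, obtaining $\delta\le\delta_1/8$. Put $a_y=\zeta\cdot\mathbf c(\cdot,y)\in\mathcal A$. By (5.3), $|a_y|\le r^{1-L_2}$.

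Let $\|u\|\le1$, and let $E$ be the set of $y\in J\cap Y'$ with $|\int ue^{ia_y}d\mu_I|\ge r^\delta$. It suffices to show that $\nu_J(E)\le r^{2\delta}$.

Suppose not. The $a_y$ with $y\in E$ are covered by $r^{-\delta_1/2}$ unit balls. So one ball contains $a_y$ for all $y$ in a set $E'$ with $\nu_J(E')\ge r^{3\delta_1/4}$.

By (5.3), there are $x_1,x_2\in I$ such that $b(y)=a_y(x_1)-a_y(x_2)$ has $\operatorname{osc}_Jb\ge c|\zeta|$. On $E'$ its oscillation is at most $2$. Hence $|\int_{E'}e^{itb}d\nu_J|\ge\nu_J(E')/2\ge r^{\delta_1}$ for $|t|\le1/2$. Among these multiples $tb$, at least $cr^{-\eta}$ are $1$-separated. This contradicts the choice of $\delta_1$. ∎

## 7. Proof of Proposition 5.2

Let $\mathbb G_j$ be the quotient of $\mathbb G$ of step $j$. Let $\mathsf P(j,A)$ be the conclusion of the proposition on $\mathbb G_j$, with $r^A$ in place of $r^K$, for both $T$ and $T^*$. We require $\delta$ to be independent of the compact set. The operator $T^*$ has the same form as $T$, so it is enough to argue for $T$.

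Plancherel's theorem and Proposition 5.1 give $\mathsf P(1,L_1)$. We show that $\mathsf P(j-1,A')$ implies $\mathsf P(j,A)$ when $A'\ge(A+1)(\dim\mathbb G+1)$. The proposition follows by induction.

Write $g=(\bar g,t)$, where $\bar g\in\mathbb G_{j-1}$ and $t$ is in the top layer, which is central. Let $\zeta$ be the variable dual to $t$. Fix $\eta$, and take $\delta$ from $\mathsf P(j-1,A')$ for $\eta/2$. Put $R=r^{-\eta_1}$, with $\eta_1$ small. Split $u=u'+u''$, where $u'$ is the mollification of $u$ in $t$ at scale $1/R$.

**Low central frequencies.** After Fourier transform in $t$, the operator $T$ becomes the operator on $\mathbb G_{j-1}$ with an extra factor $e^{i\zeta\cdot Q}$. Here $Q$ is a polynomial in $\mathbf c$ and $\bar g$, and hence a polynomial in the pair $(e^{\mathbf c}\bar g,\bar g)$.

On a compact set, expand this factor in a double Fourier series in that pair. Each term is a product of two characters, which multiply the input and the output. The total loss, in the norms with indices $0$ and $\pm1$, is a fixed power of $1+|\zeta|$. Therefore
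$$\|Tu'\|_0\le CR^C\big(r^\delta\|u\|_0+r^{-\eta/2}\|u\|_{-1}+r^{A'}\|u\|_1\big).$$
This has the required form once $\eta_1$ is small enough. We now fix $\eta_1$.

**High central frequencies.** We may assume $\|u\|_1\le r^{-A}\|u\|_0$, since otherwise there is nothing to prove. Let $\varphi\ge0$ be a mollifier on $\mathbb G_j$ at scale $r^{A+1}$. Then $\|u''-\varphi*u''\|_0\le Cr\|u\|_0$. For an integer $n$, write
$$(T^*T)^n(\varphi*u'')(y)=\int k_{y,y'}*u''(y')\,d\nu_J(y'),\qquad k_{y,y'}\ge0.$$
Let $\bar k_{y,y'}$ be the marginal of $k_{y,y'}$ on $\mathbb G_{j-1}$. We claim that for some fixed $n$,
$$\sup_{y'}\int\|\bar k_{y,y'}\|_{L^2}^2\,d\nu_J(y)\le CR^{1/2}.\tag{7.1}$$

For fixed $y'$, the function $\bar k_{\cdot,y'}$ is the last term of a sequence $k_1,\dots,k_{2n}$. The first term is a family of translates of the marginal of $\varphi$. The others are obtained by applying $T^*$ and $T$ alternately on $\mathbb G_{j-1}$. Each $k_i$ has mass at most one on every fiber, and $r^{A'}\|k_i\|_1\le C$.

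The bound on the mass gives $\|k_i\|_{-1}\le\tau\|k_i\|_0+C\tau^{-\dim\mathbb G}$ for $0<\tau<1$. Apply $\mathsf P(j-1,A')$ with a small $\eta_2$, and take $\tau=r^{2\eta_2}$. For some $\delta_2>0$ we get
$$\|k_{i+1}\|_0\le Cr^{\delta_2}\|k_i\|_0+Cr^{-C\eta_2}.$$
Taking $\eta_2$ small and then $n$ large proves (7.1).

The Fourier transform in $t$ decomposes $L^2(\mathbb G_j)$ into unitary representations $\pi_\zeta$ with central character $\zeta$. There are unit vectors $\xi,\xi'$ in the layers $1$ and $j-1$ with $|\zeta\cdot[\xi,\xi']|\ge c|\zeta|$. They generate a Heisenberg group, on which $\pi_\zeta$ is a multiple of a Schrödinger representation. Its orthogonality relations give
$$\iint|\langle\pi_\zeta(e^{s\xi+s'\xi'})h,h'\rangle|^2\,ds\,ds'\le C|\zeta|^{-1}\|h\|^2\|h'\|^2.$$
Integrating over cosets, we get the same bound on any compact subset of $\mathbb G_{j-1}$. By the Cauchy–Schwarz inequality,
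$$\|\pi_\zeta(k_{y,y'})\|\le C|\zeta|^{-1/2}\|\bar k_{y,y'}\|_{L^2}.$$

The function $u''$ is obtained from $u$ by a multiplier bounded by $C\min(1,|\zeta|/R)$. Together with (7.1), this gives
$$\|(T^*T)^nu''\|_0\le C(R^{-1/4}+r)\|u\|_0.$$
Finally, $\|Tu''\|_0^2\le\langle(T^*T)^nu'',u''\rangle^{1/n}\|u''\|_0^{2-2/n}$ by the spectral theorem. This proves $\mathsf P(j,A)$. ∎

## 8. Proof of Proposition 5.3

### 8.1. Flat graphs

Let $q\in M$ and $s>0$. Take a chart centered at $q$ and rescale it by $1/s$. Let $\Sigma$ be the graph, over the unit ball, of a polynomial map of bounded degree and coefficients. Assume that $\Sigma$ has positive codimension.

We call $\Sigma$ *$(s,K_*)$-flat at $q$* if it passes within $O(s^{K_*})$ of $q$, and the stable and unstable plaques through its points stay within $O(s^{K_*})$ of it over the unit ball.

**Lemma 8.1.** *There are a structural $K_*$ and a ball $O'\subset M$ with the following property. Let $s$ be small. Suppose that the forward and backward orbits of $q$ enter $O'$ during each interval $[t,2t]$ with $s^{K_*}\le\beta^t\le s$. Then no graph is $(s,K_*)$-flat at $q$.*

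*Proof.* Suppose that $\Sigma$ is flat at $q$. Call a quantity *negligible* if it is $O(s^{cK_*-C})$, where $c,C>0$ are structural and independent of $K_*$. The argument has a structural number of steps, each of which may worsen $c$ and $C$. We choose $K_*$ at the end.

Identify $E^c_*=(E^s\oplus E^u)^\perp$ with $(E^c)^*$. The derivatives of the holonomies between center leaves transport $E^c_*$ along stable and unstable leaves. We call the resulting sections *parallel*.

Consider the points at negligible distance from $\Sigma$. By (P1), their plaques also stay at negligible distance from it. Interpolation between $C^0$ and $C^2$ shows that the conormal space of $\Sigma$ annihilates $E^s\oplus E^u$ up to a negligible error. So it is negligibly close to a nonzero subspace $\mathcal V\subset E^c_*$, and $\Sigma$ is uniformly transverse to center leaves.

Holonomies match the intersections of $\Sigma$ with center leaves, up to a negligible error. By interpolation again, $\mathcal V$ is parallel up to a negligible error.

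By a *family* we mean a closed $f$-invariant subset $\mathcal F\subset E^c_*$ whose fibers are linear subspaces. Its *rank* is the least dimension of a fiber. The rank is attained on an open invariant set, which has full measure, and $\mathcal F$ is continuous there.

We say that $\mathcal F$ *confines* $\mathcal V$ if the unit covectors of $\mathcal V$ are negligibly close to $\mathcal F$ at all the points considered above that lie within $s^C$ of $q$. We will construct a confining family of rank zero. Each step will need a property that holds near almost every point of $M$. We take for $O'$ a ball whose double has all these properties.

**Step 1: covectors with smooth parallel sections.** Fix an integer $k_0\ge\Lambda+5$. Let $|\!|\!|\cdot|\!|\!|$ be the $W^{k_0,\infty}$ norm of sections of $T^*M$ over unit unstable plaques. The chain rule and interpolation give, for a large fixed $\ell$,
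$$|\!|\!|\xi_{n+\ell}|\!|\!|\le\beta^{2\ell}|\!|\!|\xi_n|\!|\!|+C\|\xi_n\|_{C^0}.\tag{8.1}$$

Let $\mathcal F^u(p)$ consist of the covectors whose parallel section satisfies $|\!|\!|\xi_{-n}|\!|\!|=O(\beta^{-n})$ on the plaques at $f^{-n}p$. By (8.1), these sections satisfy $|\!|\!|\xi_n|\!|\!|\le C|\xi_n|$ for all $n$, with a uniform constant. Hence $\mathcal F^u$ is a family. It is invariant under unstable holonomy.

Let $\mathcal K(p)$ be the larger space of covectors whose parallel section has finite norm on $W^u_1(p)$. Then $f_*\mathcal K(p)\subset\mathcal K(fp)$, and by comparing dimensions, equality holds almost everywhere. By (8.1), the supremum of $|\!|\!|\xi|\!|\!|/|\xi|$ on $\mathcal K$ is eventually below a fixed constant along almost every orbit. So it is bounded almost everywhere, and $\mathcal K=\mathcal F^u$ almost everywhere.

We claim that $\mathcal F^u$ confines $\mathcal V$. By invariance under unstable holonomy, it suffices to consider a point $q'\in W^{cs}_{loc}(q)$ and a unit covector $\xi\in\mathcal V(q')$.

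The restriction of the parallel section of $\xi$ to $E^c\oplus E^u$ is $C^{k_0}$, by (P2). Let $\tilde\xi$ be the conormal section of $\Sigma$, extended by vertical translation, whose restriction to $E^c\oplus E^u$ is closest to it. On a plaque of radius comparable to $s$, the section $\tilde\xi$ has $C^{k_0}$ norm $O(s^{-C})$. It is within a negligible distance $\varepsilon\ge s^{K_*}$ of the parallel section.

Choose $t$ with $f^tq\in O'$ and $\varepsilon^{1/(2\Lambda)}\le\beta^t\le\varepsilon^{1/(5\Lambda)}$. Then $f^tq'$ is close to $f^tq$. Write $\xi=\xi'+\xi''$, where $\xi'\in\mathcal F^u$ and $\xi''_t\perp\mathcal F^u$.

Apply (8.1) to $\tilde\xi-\xi'$, starting when its domain contains a unit plaque. Its $C^0$ norm at a time $n\le t$ is $O(\beta^{-\epsilon(t-n)}|\xi''_t|+\varepsilon^{1/2})$. We obtain
$$|\!|\!|(\tilde\xi-\xi')_t|\!|\!|\le C_1|\xi''_t|+\varepsilon',\qquad\|(\tilde\xi-\xi')_t-\xi''_t\|_{C^0}\le\varepsilon',$$
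where $\varepsilon'$ is negligible and $C_1$ depends only on $f$.

Consider a point where $\mathcal F^u$ is continuous and equals $\mathcal K$. By Ascoli's theorem, near such a point no unit parallel section orthogonal to $\mathcal F^u$ is sufficiently $C^0$-close to a section of norm at most $2C_1$. Hence $|\xi''_t|\le C\varepsilon'$. Pulling back to time zero proves the claim. In the same way, a family $\mathcal F^s$ confines $\mathcal V$.

**Step 2: passing to smaller families.** Let $\mathsf n_p$ be a lower semicontinuous field of seminorms on $E^c_*$. Suppose that it vanishes on a family $\mathcal F'$, and that its kernel equals $\mathcal F'$ almost everywhere. By compactness, near almost every point,
$$\operatorname{dist}(\xi,\mathcal F'(p))\le C\,\mathsf n_p(\xi).\tag{8.2}$$
We use this at a time $t$ with $f^tq\in O'$ and with $\beta^t$ a structural power of $s$. This only shrinks the radius $s^C$ to a higher structural power. It gives three rules.

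(a) If $\mathcal F$ and $\mathcal F_1$ confine $\mathcal V$, so does $\mathcal F\cap\mathcal F_1$. Take for $\mathsf n$ the sum of the two distances.

(b) If $\mathcal F$ confines $\mathcal V$, so does any subfamily of the same rank. Take for $\mathsf n$ the distance to $\mathcal F$.

(c) If $\mathcal F$ confines $\mathcal V$, so does its *u-core*, the family of covectors whose parallel section stays in $\mathcal F$ along the whole unstable leaf. The same holds for the s-core.

For (c), take for $\mathsf n_p(\xi)$ the supremum over the open plaque $W^u_1(p)$ of the distance from the parallel section to $\mathcal F$. The map $f_*$ sends its kernel at $p$ into its kernel at $fp$, and onto it almost everywhere. So the kernel is almost everywhere the u-core. Choose $t$ so large that the unit plaque at time $t$ pulls back into the ball where $\mathcal F$ confines $\mathcal V$. Then $\mathsf n(\xi_t)$ is negligible for $\xi\in\mathcal V$, and (8.2) applies.

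**Step 3: lowering the rank.** Let $\mathcal F\subset\mathcal F^u\cap\mathcal F^s$ be a confining family of positive rank. If one of its cores has smaller rank, we pass to that core.

Otherwise, $\mathcal F$ equals both cores almost everywhere. By absolute continuity, for almost every $p$ a dense set of su-paths starting at $p$ has all its corners in this set of full measure. Since $\mathcal F$ is closed, every su-path from $p$ transports $\mathcal F(p)$ into $\mathcal F$. The covectors that stay in $\mathcal F$ along all su-paths thus form a subfamily of the same rank.

By (b), we may assume that $\mathcal F$ is invariant under all holonomies. By accessibility it is then a continuous subbundle. Its annihilator is a distribution $\mathcal D=E^s\oplus F\oplus E^u$, with $F\subsetneq E^c$.

We show that $\mathcal D$ is $C^2$. It is uniformly $C^3$ along $W^u$ and $W^s$, because $\mathcal F\subset\mathcal F^u\cap\mathcal F^s$.

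Along the center we use the following theorem of [RSS] and [W2, Theorem B]. Suppose that a locally compact subset of a manifold is $C^k$-homogeneous, meaning that local $C^k$ diffeomorphisms preserving it take any of its points to any other. Then it is a $C^k$ submanifold.

By accessibility and (P2), this applies to the graph of $F$ over a center disk. The projection of the graph to the disk has a regular point by Sard's theorem, so by homogeneity it is regular everywhere. With (P2) and (P3), we see that $\mathcal D$ is uniformly $C^3$ along $W^c$.

By Journé's theorem [J], a function that is uniformly $C^{2,1/2}$ along two transverse foliations with uniformly $C^{2,1/2}$ leaves is $C^{2,1/2}$. Apply this inside the leaves of $W^{cu}$, and then to the pair $W^{cu},W^s$. Thus $\mathcal D$ is $C^2$.

If $\mathcal D$ were involutive, its leaves would be saturated by su-paths, contradicting accessibility. So the family
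$$\mathcal F'=\{\xi\in\mathcal F:\ \xi([\mathcal D,\mathcal D])=0\}$$
has smaller rank than $\mathcal F$.

Let $P=0$ be a normalized defining equation of the graph $\Sigma$, and let $Z,Z'$ be $C^2$ sections of $\mathcal D$. Since $\mathcal F$ confines $\mathcal V$, the functions $ZP$ and $Z'P$ are negligible on $\Sigma\cap B(q,s^C)$. By interpolation, so are their derivatives along $\Sigma$. The fields $Z,Z'$ are tangent to $\Sigma$ up to a negligible error, so $[Z,Z']P$ is negligible.

The tensor $\xi([Z,Z'])$, for $\xi\in\mathcal F$, is $f$-invariant. So it remains negligible at the time $t$ of Step 2. Apply (8.2), where $\mathsf n(\xi)$ is the distance to $\mathcal F$ plus the norm of this tensor at the orthogonal projection of $\xi$ to $\mathcal F$. We conclude that $\mathcal F'$ confines $\mathcal V$.

Start from $\mathcal F^u\cap\mathcal F^s$. After at most $d_c$ repetitions of Step 3, we reach a confining family of rank zero. It vanishes near $O'$, while a unit covector of $\mathcal V$ has norm at least $s^C$ at a time when its base point is there. For large $K_*$ this is a contradiction. ∎

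### 8.2. Interpolation

**Lemma 8.2.** *In $\mathbb R^{d_1}\times\mathbb R^{d_2}\times\mathbb R^{d_3}$, consider two bounded continuous families of graphs over balls of radius $4$. The graph $U_b$ lies over the first factor and passes over the point $(0,b)$. The graph $S_a$ lies over the second factor and passes over $(a,0)$. Here $|a|,|b|\le3$.*

*Suppose that the $j$-th derivatives of these graphs are $O(\tau^j)$ for $1\le j\le k$. Suppose also that each $U_b$ passes within $O(\tau^k)$ of each $S_a$. If $\tau$ is small, there is a polynomial map $P:\mathbb R^{d_1+d_2}\to\mathbb R^{d_3}$, of bounded degree and coefficients, whose graph is within $O(\tau^k)$ of all of them over the unit ball.*

*Proof.* By a degree argument, the projections of each family cover the base, away from its boundary. The projections of $U$ and $S$ meet at one point, which we call $U\cap S$. Over it the two heights differ by $O(\tau^k)$.

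Let $t$ denote the last coordinate. We construct $P_i$, for $0\le i\le k$, such that $h=t-P_i$ is $O(\tau^i)$ on both families. The domain shrinks slightly at each step. Start with $P_0=0$.

Given $P_i$, the restriction of $h$ to each graph is within $O(\tau^k)$ of a polynomial of some bounded degree $e$, with coefficients $O(\tau^i)$. Choose interpolation nodes $a_\alpha$ and $b_{\alpha'}$ for polynomials of degree $e$, with Lagrange polynomials $\ell_\alpha$ and $\ell'_{\alpha'}$.

Let $U$ pass over $(a,b)$. The point $U\cap S_{a_\alpha}$ is $(a_\alpha,b)+O(\tau)$. Interpolate along $U$, and then along each $S_{a_\alpha}$. At the point of $U$ over $(a,b)$ this gives
$$h=\sum_{\alpha,\alpha'}\ell_\alpha(a)\,\ell'_{\alpha'}(b)\,h(U_{b_{\alpha'}}\cap S_{a_\alpha})+O(\tau^{i+1}).$$
Add this sum to $P_i$ to obtain $P_{i+1}$. ∎

### 8.3. End of the proof

Let $O$ be a ball whose closure lies in $O'$. Let $A$ be large in terms of $K_*$ and $\theta$, and put $C_*=\Lambda A^{d_c}$.

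Suppose that the proposition fails at $z$. By the pigeonhole principle, there are $K_1=\Lambda A^i$, with $i<d_c$, and an integer $e<d_c$ with the following property. The map $\xi\mapsto Z_\xi(z)$ has $e$ singular values at least $r^{K_1}$, and the others are at most $r^{AK_1}$.

Put $\Psi(g)=\Phi(g)z$. By (5.5), the singular values of $D\Psi$ obey the same bounds, up to constants, at all bounded $g$. Restrict $\Psi$ to the ball of radius $cr^{K_1}$ in the span of the first $e$ singular directions. Its image contains an $e$-dimensional graph $\Sigma_0$ through $z$, of radius $cr^{2K_1}$, whose $j$-th derivatives are $O(r^{-2jK_1})$.

By the gap in the singular values, each $Z_\xi$ with bounded $\xi$ is tangent to $\Sigma_0$ up to $O(r^{(A-1)K_1})$. By Gronwall's inequality, its flow for unit time stays within this distance of $\Sigma_0$, as long as it remains over the domain of the graph.

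Let $q=[x_0,y_0,z]$ and $s=r^{10K_1/\theta^2}$. Consider the quadrilaterals within distance $Cs$ of $q$. Their parameters $x,y$ are within $O(s^\theta)$ of $x_0,y_0$. They therefore lie in $I^+\times J^+$, since the roots have depth at most $2n_0$. The vector field in (5.4) is $O(r^{10K_1})$ for these parameters. Hence $\tilde g_{xy}^{\pm1}$ maps $\Sigma_0\cap B(z,Cs)$ to within $O(r^{(A-1)K_1})$ of $\Sigma_0$.

Define the disks
$$S_x=\bigcup_{z'\in\Sigma_0}S\big(x,\ g_{xy_0}^{-1}g_{x_0y_0}z'\big).$$
By the definition of $\tilde g_{xy}$, each unstable plaque through $S_{x_0}$ passes within $O(r^{(A-1)K_1})$ of each $S_x$, inside $B(q,Cs)$.

Take a chart at $q$ whose first two axes are $E^u(q)$ and $T_qS_{x_0}$, and rescale it by $1/s$. By (P1), (P2) and the bounds on $\Sigma_0$, these unstable plaques and the disks $S_x$ satisfy the hypotheses of Lemma 8.2. Here $\tau=s^\theta$, and $k$ can be any prescribed integer if $A$ is large.

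Each point of the resulting polynomial graph is within $O(\tau^k)$ of a member of each family. The disks $S_x$ are unions of stable plaques. So by (P1), the graph is $(s,K_*)$-flat at $q$ once $\theta^2k\ge K_*$. Its codimension is $d_c-e>0$.

The forward orbit of $q$ shadows that of $x_0$ up to time $N$, and its backward orbit shadows that of $y_0$. So $q$ satisfies the hypothesis of Lemma 8.1. This contradiction proves Proposition 5.3, and completes the proof of Theorem 1.1. ∎

## References

[AV] A. Avila, M. Viana, Stable accessibility with 2-dimensional center, *Astérisque* 416 (2020).

[BG] J. Bourgain, A. Gamburd, On the spectral gap for finitely-generated subgroups of SU(2), *Invent. Math.* 171 (2008).

[Bu] D. Burguet, SRB measures for $C^\infty$ surface diffeomorphisms, *Invent. Math.* 235 (2024).

[BP] K. Burns, M. Pollicott, Stable ergodicity and frame flows, *Geom. Dedicata* 98 (2003).

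[BW1] K. Burns, A. Wilkinson, Stable ergodicity of skew products, *Ann. Sci. ENS* 32 (1999).

[BW2] K. Burns, A. Wilkinson, On the ergodicity of partially hyperbolic systems, *Ann. of Math.* 171 (2010).

[Ch] M. Christ, A $T(b)$ theorem with remarks on analytic capacity and the Cauchy integral, *Colloq. Math.* 60/61 (1990).

[CYZ] S. Crovisier, D. Yang, J. Zhang, Empirical measures of partially hyperbolic attractors, *Comm. Math. Phys.* 375 (2020).

[DD] J. DeWitt, D. Dolgopyat, Expanding on average diffeomorphisms of surfaces: exponential mixing, arXiv:2410.08445.

[Di] P. Didier, Stability of accessibility, *Ergodic Theory Dynam. Systems* 23 (2003).

[D1] D. Dolgopyat, On decay of correlations in Anosov flows, *Ann. of Math.* 147 (1998).

[D2] D. Dolgopyat, On dynamics of mostly contracting diffeomorphisms, *Comm. Math. Phys.* 213 (2000).

[D3] D. Dolgopyat, On mixing properties of compact group extensions of hyperbolic systems, *Israel J. Math.* 130 (2002).

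[D4] D. Dolgopyat, Limit theorems for partially hyperbolic systems, *Trans. AMS* 356 (2004).

[DKRH] D. Dolgopyat, A. Kanigowski, F. Rodriguez Hertz, Exponential mixing implies Bernoulli, *Ann. of Math.* 199 (2024).

[DW] D. Dolgopyat, A. Wilkinson, Stable accessibility is $C^1$ dense, *Astérisque* 287 (2003).

[DQ] C. Dong, Q. Qiao, Exponential mixing for smooth time changes of partially hyperbolic homogeneous flows, arXiv:2612.40993.

[DJ] S. Dyatlov, L. Jin, Dolgopyat's method and the fractal uncertainty principle, *Anal. PDE* 11 (2018).

[GPS] M. Grayson, C. Pugh, M. Shub, Stably ergodic diffeomorphisms, *Ann. of Math.* 140 (1994).

[HPS] M. Hirsch, C. Pugh, M. Shub, *Invariant manifolds*, Lecture Notes in Math. 583 (1977).

[J] J.-L. Journé, A regularity lemma for functions of several variables, *Rev. Mat. Iberoam.* 4 (1988).

[Kh] O. Khalil, Exponential mixing via additive combinatorics, arXiv:2305.00527.

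[L] C. Liverani, On contact Anosov flows, *Ann. of Math.* 159 (2004).

[PS] C. Pugh, M. Shub, Stable ergodicity and julienne quasi-conformality, *J. Eur. Math. Soc.* 2 (2000).

[PSW] C. Pugh, M. Shub, A. Wilkinson, Hölder foliations, *Duke Math. J.* 86 (1997).

[RSS] D. Repovš, A. Skopenkov, E. Ščepin, $C^1$-homogeneous compacta in $\mathbb R^n$ are $C^1$-submanifolds of $\mathbb R^n$, *Proc. AMS* 124 (1996).

[RS] L. Rothschild, E. Stein, Hypoelliptic differential operators and nilpotent groups, *Acta Math.* 137 (1976).

[T] M. Tsujii, Exponential mixing for generic volume-preserving Anosov flows in dimension three, *J. Math. Soc. Japan* 70 (2018).

[TZ1] M. Tsujii, Z. Zhang, Smooth mixing Anosov flows in dimension three are exponentially mixing, *Ann. of Math.* 197 (2023).

[TZ2] M. Tsujii, Z. Zhang, Perturbation of the time-1 map of a generic volume-preserving 3-dimensional Anosov flow, arXiv:2604.18891.

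[W1] A. Wilkinson, Conservative partially hyperbolic dynamics, *Proc. ICM* 2010.

[W2] A. Wilkinson, The cohomological equation for partially hyperbolic diffeomorphisms, *Astérisque* 358 (2013).

[Wu] W. Wu, Exponential mixing of frame flows in negative curvature, arXiv:2612.32366.

[Y] Y. Yomdin, Volume growth and entropy, *Israel J. Math.* 57 (1987).
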